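\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\sm}{\setminus}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1. #2.}}

\title{Optimal packings of trees in dense regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graham and H\"aggkvist conjectured that every $2m$-regular graph decomposes into copies of any given tree with $m$ edges. We prove this for all large dense graphs and all trees of maximum degree at most $m^{1-c}$. So in dense graphs the conjecture holds for all bounded degree trees, and for almost all trees. No quasi-randomness or connectivity is required of the host graph. We also show that the bounded degree case of the tree packing conjecture remains true, in exact form, when $K_n$ is replaced by any regular graph of degree at least $(1/2+o(1))n$. The proofs combine random walks, pseudorandom hypergraph matchings, two absorbing arguments and a method for routing trees across sparse cuts.
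\end{abstract}
\maketitle

\section{Introduction}

A family $\cT$ of graphs \emph{packs} into a graph $G$ if $G$ contains pairwise edge-disjoint copies of its members. If these copies use every edge, then $G$ \emph{decomposes} into $\cT$. Over the last decade it has become possible to decompose graphs into trees whose order is comparable to that of the host. The general results of this kind, starting with the work of Joos, Kim, K\"uhn and Osthus~\cite{JKKO}, assume that the host is complete or quasi-random. In this paper we obtain exact decompositions of dense graphs which need not be quasi-random in any sense.

\subsection{Packing trees into regular graphs}

Ringel~\cite{Rin} conjectured that $K_{2m+1}$ decomposes into copies of any tree with $m$ edges. This was proved for large bounded degree trees in~\cite{JKKO}. It was then proved for all large trees by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}, the latter also treating dense quasi-random hosts. The following conjecture from 1989 asserts that all that matters about $K_{2m+1}$ is its degree.

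\begin{conjecture}[Graham and H\"aggkvist, see \cite{Hag}]\label{conj:GH}
For every tree $T$ with $m$ edges, every $2m$-regular graph decomposes into copies of $T$.
\end{conjecture}

Beyond quasi-random hosts, Conjecture~\ref{conj:GH} is known in special situations: for instance, when the girth of the host is large compared with the diameter of $T$~\cite{Hag}, and for certain Cartesian products~\cite{JKW}. To our knowledge it is open even for paths, and even in dense hosts. Short paths are treated in~\cite{BT}, and Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS} obtained approximate decompositions into long paths. Our main result covers all dense hosts.

\begin{theorem}\label{thm:GH}
For all $\alpha,c>0$ there is $m_0$ such that the following holds for all $m\ge m_0$. Let $T$ be a tree with $m$ edges and $\Delta(T)\le m^{1-c}$. Then every $2m$-regular graph on at most $m/\alpha$ vertices decomposes into copies of $T$.
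\end{theorem}

Almost all trees have logarithmic maximum degree, so the theorem applies to almost all trees. It does not reduce to the case of well connected hosts. For example, let $m$ be even, delete a matching of size $m/2$ from each of two copies of $K_{2m+1}$, and join the $2m$ affected vertices to a new vertex. Neither side of this cut vertex has a multiple of $m$ edges, so some copies of $T$ have to cross it, in exactly the right proportions.

\subsection{Graphs of large minimum degree}

The tree packing conjecture of Gy\'arf\'as and Lehel~\cite{GL} states that $K_n$ decomposes into any trees $T_1,\dots,T_n$ with $|T_i|=i$. For large $n$ it was proved for bounded degree trees in~\cite{JKKO}, and for maximum degree $o(n/\log n)$ by Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT}. Janzer and Montgomery~\cite{JM} packed linearly many of the largest trees without any degree restriction. Condon, Kim, K\"uhn and Osthus~\cite{CKKO} proved an approximate version for bounded degree trees in regular hosts of degree at least $(1/2+o(1))n$. The possibility of an exact version was raised in~\cite{JKKO}, and we prove one.

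\begin{theorem}\label{thm:TPC}
For all $\Delta\in\mathbb N$ and $\alpha>0$ there is $n_0$ such that the following holds for all $n\ge n_0$. Let $G$ be a regular graph on $n$ vertices of degree at least $(1/2+\alpha)n$. Let $T_1,\dots,T_k$ be trees with $|T_i|=i$, $\Delta(T_i)\le\Delta$ and $\binom k2\le e(G)$. Then $T_1,\dots,T_k$ pack into $G$.
\end{theorem}

For trees whose order is below the minimum degree, the host need not be regular. Here and below $e(\cT)$ is the total number of edges in $\cT$.

\begin{theorem}\label{thm:Dirac}
For all $\alpha,c>0$ there is $n_0$ such that the following holds for all $n\ge n_0$. Let $G$ be a graph on $n$ vertices with $\delta(G)\ge(1/2+\alpha)n$. Let $\cT$ be a family of trees with $e(\cT)\le e(G)$, in which every $T$ satisfies $|T|\le(1-\alpha)\delta(G)$ and $\Delta(T)\le n^{1-c}$. Then $\cT$ packs into $G$.
\end{theorem}

For copies of one fixed tree this is due to Yuster~\cite{Yus}. Two disjoint cliques show that the constant $1/2$ cannot be lowered. The factor $1-\alpha$ cannot be replaced by $1+\alpha$, since a graph with all degrees odd does not decompose into fewer than $n/2$ paths.

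Both theorems are derived from the next one. We write $P_G$ for the transition matrix of the simple random walk on $G$.

\begin{theorem}\label{thm:general}
For all $\alpha,c>0$, all $t\ge2$ and all even $\ell\ge 2$ there is $n_0$ such that the following holds for all $n\ge n_0$. Let $G$ be a graph on $n$ vertices in which any two vertices, possibly equal, are joined by at least $\alpha n^{\ell-1}$ walks of length $\ell$. Let $\cT$ be a family of at least $(1/2+\alpha)n$ trees with $e(\cT)=e(G)$. Suppose that every $T\in\cT$ satisfies
\[
e(T)\ge\alpha n,\qquad \Delta(T)^{t-1}\le n^{1-c},\qquad |T|\cdot\max_{u,v}P_G^t(u,v)\le1-\alpha .
\]
Then $G$ decomposes into $\cT$.
\end{theorem}

If $G$ is quasi-random, then all entries of $P_G^3$ are close to $1/n$. So Theorem~\ref{thm:general} contains the tree case of the main theorem of~\cite{JKKO}.

\subsection{Further work and open problems}

We do not settle Conjecture~\ref{conj:GH} in full. Density is used throughout, in particular to split the host into boundedly many well connected parts. The bound on $\Delta(T)$ is needed for our concentration estimates and for the codegree condition in Theorem~\ref{thm:EGJ}. Removing it for dense hosts seems the natural next problem. Our results also say nothing new about the tree packing conjecture in $K_n$ itself.

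\section{Outline of the argument}

\subsection{Hosts without sparse cuts}

Map a tree into an arbitrary graph by a stationary random walk indexed by the tree, an idea used in various forms in~\cite{BHPT,JKKO}. Each tree edge then lands on a uniformly random host edge. If the host mixes well and the tree is not too large, we obtain a fractional packing which covers the edges evenly. To round it, we embed a small skeleton of each tree at random. We then place the remaining bounded pieces using the matching theorem of Ehard, Glock and Joos~\cite{EGJ}.

To make the packing exact we use the standard fact that a tree has many leaves or many long bare paths (see~\cite{Kri}). In the first case we hold back some leaves. We orient the uncovered edges so that the outdegree of each vertex equals the number of leaves waiting there, and then match leaves to arcs. Finishing with leaves and an orientation goes back to~\cite{JKKO}; see also~\cite{ABCHPT,KS}.

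In the second case we use iterative absorption~\cite{KKO,GKLMO,JKKO}. Bare paths cover all edges outside a shrinking sequence of vertex sets. As in~\cite{JKKO}, single leaves correct parities and absorb the last few edges. Since our bare paths are very long, every round of the iteration can be done greedily.

\subsection{Arbitrary dense regular graphs}

A dense graph splits into a few well connected parts, some of which may be bipartite, together with a few exceptional vertices and a sparse set of bad edges. Decompositions of this kind appear in~\cite{KLOS,GrL}. We have to cover the bad edges and the edges at exceptional vertices, while leaving a multiple of $m$ edges in each part.

Parts which share an exceptional vertex can exchange any number of edges through $O(\log n)$ copies of $T$. Parts which are not related in this way are balanced by regularity, provided that each side of a cut pays for half of the edges across it. If $T$ has many leaves, an Eulerian orientation achieves this. Otherwise we use pairs of copies of $T$ which cross the cut at the same tree edges but in opposite directions.

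\subsection{Organisation of the paper}

Section~\ref{sec:prelim} contains notation and tools. In Section~\ref{sec:approx} we prove the approximate packing lemma. Sections~\ref{sec:leaves} and~\ref{sec:paths} contain the two absorbing arguments, and Section~\ref{sec:structure} describes the structure of dense graphs. All four theorems are proved in Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}

Constants in a hierarchy such as $1/n\ll a\ll b$ are chosen from right to left. We write $x=y\pm z$ if $|x-y|\le z$, and we omit rounding where it is immaterial. We may always assume that $\alpha,c\le1/2$. The letter $\ell$ denotes a positive even integer. A path in a forest is \emph{bare} if its inner vertices have degree two.

The \emph{sides} of a connected graph $H$ are its two vertex classes if $H$ is bipartite. Otherwise $V(H)$ is its only side. Subgraphs of $H$ inherit the sides of $H$. A \emph{colouring} of a forest assigns a side to each vertex, so that adjacent vertices receive different sides if there are two. Embeddings of coloured forests must map each vertex into its side.

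\subsection{Probabilistic tools}

We use the Chernoff bounds and Janson's inequality (see~\cite{JLR}), as well as the following version of the former for adapted sums.

\begin{lemma}\label{lem:conc}
Let $X_1,\dots,X_k\in[0,b]$ be adapted to a filtration $(\mathcal F_j)$, and let $Y=\sum_j\mathbb E[X_j\mid\mathcal F_{j-1}]$. Then for $0<\theta\le1$ and $a>0$,
\[
\Pro\Big[\big|\textstyle\sum_jX_j-Y\big|\ge\theta Y+a\Big]\le2e^{-\theta a/b}.
\]
\end{lemma}
\begin{proof}
We may take $b=1$. On $[0,1]$ we have $e^{\pm\theta x}\le1+(\pm\theta+\theta^2)x$. Hence $\exp(\pm\theta\sum_jX_j-(\pm\theta+\theta^2)Y)$ has expectation at most $1$. Now apply Markov's inequality.
\end{proof}

\begin{theorem}[Ehard, Glock and Joos {\cite[Theorem 1.2]{EGJ}}]\label{thm:EGJ}
For every $r\ge2$ there is $\eps>0$ such that the following holds for large $D$. Let $\mathcal G$ be an $r$-uniform hypergraph with degrees at most $D$, codegrees at most $D^{1/2}$ and at most $\exp(D^{\eps^2})$ edges. Let $\mathcal W$ be a set of at most $\exp(D^{\eps^2})$ functions $\omega:E(\mathcal G)\to\mathbb R_{\ge0}$, each with $\omega(E(\mathcal G))\ge D^{3/2}\max\omega$. Then $\mathcal G$ has a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm D^{-\eps})\omega(E(\mathcal G))/D$ for all $\omega\in\mathcal W$.
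\end{theorem}

\begin{corollary}\label{cor:frac}
Suppose $1/n\ll\zeta,c,1/r$. Let $\mathcal G$ be a hypergraph with at most $n^r$ edges, possibly parallel, each of size at most $r$. Give the edges weights $x(e)\ge0$ so that the edges containing any given vertex have total weight at most $1$, and those containing any given pair have total weight at most $n^{-c}$. Let $\mathcal W$ be a set of at most $n^{10}$ functions $\omega:E(\mathcal G)\to[0,r]$ with $\sum_ex(e)\omega(e)\le rn$. Then $\mathcal G$ has a matching $\mathcal M$ with $\omega(\mathcal M)=\sum_ex(e)\omega(e)\pm\zeta n$ for all $\omega\in\mathcal W$.
\end{corollary}
\begin{proof}
Add $n$ new isolated edges of size one and weight $1$, and let $\omega_0$ be their indicator function. Independently replace each edge $e$ by a Poisson number of copies with mean $n^cx(e)$. Pad each copy to size $r+1$ with vertices of its own. With high probability all degrees are at most $D=n^c+n^{2c/3}$ and all codegrees are at most $D^{1/2}$. Moreover, the total value of $\omega_0$ and of each $\omega+\omega_0$ is $1\pm o(1)$ times its expectation, which is at least $n^{1+c}$. Apply Theorem~\ref{thm:EGJ} to these functions and subtract.
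\end{proof}

\subsection{Linked graphs}

We say that $H$ is \emph{$(\ell,\eta,n)$-linked through $Z\subseteq V(H)$} if
\begin{itemize}
\item $|Z|\le n$ and every vertex of $H$ has at least $\eta n$ neighbours in $Z$, and
\item any two vertices of the same side, possibly equal, are joined by at least $\eta n^{\ell-1}$ walks of length $\ell$ whose inner vertices lie in $Z$.
\end{itemize}
We omit $Z$ if $Z=V(H)$.

\begin{proposition}\label{prop:linked}
Suppose $1/n\ll\theta\ll\eta,1/\ell$, and let $H$ be $(\ell,\eta,n)$-linked through $Z$.
\begin{enumerate}[label=\rm(\roman*)]
\item If we remove at most $\theta n$ vertices from $Z$ and a subgraph of maximum degree at most $\theta n$ from $H$, the result is $(\ell,\eta/2,n)$-linked through what remains of $Z$.
\item Let $p,c>0$ be constants and $qn\ge n^{c/3}$. Independently retain each edge with probability $p$ and each element of $Z$ with probability $q$. With probability $1-\exp(-n^{\Omega(1)})$ the result is $(\ell,\eta(p/2)^\ell,2qn)$-linked, and so $(\ell,\eta(pq/2)^\ell,n)$-linked, through the retained part of $Z$.
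\item Suppose $Z=V(H)$, and consider the random walk given by edge weights in $[1,1/\eta]$. Its transition probabilities are at most $\eta^{-2}/n$. Its stationary distribution, conditioned on a side, takes values in $[\eta^2/n,\eta^{-3}/n]$ there. After $k$ steps from any vertex, the walk is within total variation distance $(1-\eta^{\ell+2})^{\lfloor k/\ell\rfloor}$ of this distribution on the appropriate side.
\item Suppose $Z=V(H)$, and let $b(u)=d_H(u)/2\pm\theta n$ be integers with sum $e(H)$. Then $H$ has an orientation in which each $u$ has outdegree $b(u)$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (i) at most $2\ell\theta n^{\ell-1}$ walks between two given vertices are lost. Part (ii) follows from the Chernoff bounds and from Janson's inequality, applied to the paths among these walks.

In (iii) the pointwise bounds are immediate. Every edge has transition probability at least $\eta/n$. So $\ell$ steps lead to any given vertex of the same side with probability at least $\eta^{\ell+1}/n$. Since each side has at least $\eta n$ vertices, two walks can be coupled to meet within $\ell$ steps with probability at least $\eta^{\ell+2}$.

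For (iv), any two vertices are joined by at least $\eta^2n^{k-1}$ walks of length $k$ for some $k\in\{\ell,\ell+1\}$. Each walk from a set $S$ to its complement $\overline S$ uses an edge between them. Hence $e(S,\overline S)\ge\eta^2|S||\overline S|/(2\ell+2)$. It follows that
\[
b(S)-e(H[S])\ge e(S,\overline S)/2-\theta n\min\{|S|,|\overline S|\}\ge0 .
\]
This is Hakimi's condition~\cite{Hak} for the orientation to exist.
\end{proof}

We will use (i) and (ii) without further comment.

\subsection{Extending a partial embedding}

\begin{lemma}\label{lem:extend}
Suppose $1/n\ll\theta\ll\eta,1/\ell$. Let $F_1,\dots,F_s$ be coloured forests. Let $H$ be $(\ell,\eta,n)$-linked through each of $Z_1,\dots,Z_s$, where $|\bigcup_i Z_i|\le n$. Suppose that an independent set of vertices of each $F_i$, called \emph{pins}, has been embedded into $V(H)$, and that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
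\item Each component of $F_i$ minus its pins sends at most two edges to pins. If it sends two, then these two pins have distance at least $\ell$ in $F_i$.
\item $|F_i|\le\theta n$ for all $i$, and $\sum_i|F_i|\le\theta n^2$.
\item For each $v\in V(H)$, the degrees of the pins mapped to $v$ sum to at most $\theta n$.
\end{enumerate}
Then these maps extend to a packing which sends the unpinned vertices of $F_i$ into $Z_i$. Moreover, each vertex of $H$ lies in at most $2\sqrt\theta n$ used edges and receives at most $2\sqrt\theta n$ unpinned vertices.
\end{lemma}
\begin{proof}
Embed the forests in turn. The \emph{load} of $v$ is the sum of $1+d(x)$ over all unpinned vertices $x$ mapped to $v$ so far. We never map an unpinned vertex to a vertex whose load exceeds $\sqrt\theta n$. This gives the stated bounds, and it excludes at most $3\sqrt\theta n$ vertices.

So after discarding these vertices, the vertices used by the current forest and all used edges, $H$ is still $(\ell,\eta/2,n)$-linked through what remains of $Z_i$. In particular, most of the walks provided are paths. If a component is adjacent to two pins, we first embed the path between them. We do this one vertex at a time until $\ell$ edges remain, and then use linkedness. All other vertices are embedded one at a time, each having at most one embedded neighbour.
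\end{proof}

\section{Approximate packings of forests}\label{sec:approx}

The main result of this section rounds a fractional packing given by random walks. Each forest may have its own weighted subgraph of the host, which allows us to keep vertices free for later use. A sparse graph $H^*$ takes care of errors.

\begin{lemma}\label{lem:approx}
Suppose $1/n\ll\eps\ll\nu\ll\xi,\eta_*,\eta,c,1/\ell,1/t$, where $t\ge2$. Let $\Delta\ge2$ satisfy $\Delta^{t-1}\le n^{1-c}$. Let $H,H^*$ be edge-disjoint graphs with the same sides on a set $V$ of at most $n$ vertices. Let $F_1,\dots,F_s$ be coloured forests with $s\le n/\eta$, $|F_i|\le n$ and $\Delta(F_i)\le\Delta$.

For each $i$, let $H_i\subseteq H$ be an $(\ell,\eta,n)$-linked graph on a set $U_i$, with edge weights $w_i(e)\in[1,1/\eta]$ and transition matrix $P_i$. Put $w_i(e)=0$ for $e\notin H_i$. Let $H^*$ be $(\ell,\eta_*,n)$-linked through a set $Z_i\subseteq V\sm U_i$. Assume that
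\begin{enumerate}[label=\rm(a\arabic*)]
\item $\sum_ie(F_i)\,w_i(e)/w_i(H_i)=1-2\xi\pm\xi$ for every edge $e$ of $H$;
\item $|F_i|\,P_i^t(u,v)\le1-\eta$ for all $i$ and all distinct $u,v\in U_i$.
\end{enumerate}
Let $g$ assign weights in $[0,\Delta]$ to the vertices of the forests, so that $g(F_i)\le n$ and at most $\eps n$ vertices of each $F_i$ have weight above $1$. Let $\cI$ and $\cQ$ be families of at most $n^4$ subsets of $[s]$ and of $V$, respectively.

Then there is a packing of the $F_i$ into $H\cup H^*$ which maps $F_i$ into $U_i\cup Z_i$ and has the properties below. Here $g_i(Q)$ is the weight of the vertices of $F_i$ mapped into $Q$. For $x\in F_i$, we write $\pi_x$ for the stationary distribution of $P_i$ conditioned on the side of $x$.
\begin{enumerate}[label=\rm(A\arabic*)]
\item The unused edges of $H$ have maximum degree at most $4\xi n$. The used edges of $H^*$ have maximum degree at most $\nu n$, and $F_i$ uses at most $\nu n$ vertices of $Z_i$.
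\item $\sum_{i\in I}g_i(u)=\sum_{i\in I}\sum_{x\in F_i}g(x)\pi_x(u)\pm\nu n$ for all $I\in\cI$ and $u\in V$.
\item $g_i(Q)\le g(F_i)\max_uP_i(u,Q)+\nu n$ for all $i$ and all $Q\in\cQ$.
\item $\sum_{i\in I}g_i(Q)\le(5\eta^{-3}|Q|+\nu n)|Q|$ for all $I\subseteq[s]$ and $Q\subseteq V$ with $|I|\le|Q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\lceil1/\eps\rceil$, $\eps_1=\eps^{1/4}$ and $\eps_2=\eps^{1/8}$. Implicit constants depend only on $\eta,\ell,t$.

\step{1}{Cutting the forests}
Root each component of $F_i$. Cutting from the bottom up, we find at most $\eps n$ vertices whose removal leaves components of order at most $M$. Add all vertices of weight above $1$, and close the set under taking lowest common ancestors. The resulting set $S_i'$ has at most $4\eps n$ vertices. Every component of $F_i-S_i'$ has at most two neighbours in $S_i'$, and at most $4\eps n$ components have two.

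For each component with two such neighbours, consider the path through it which joins them. If this path has at most $\sqrt M$ inner vertices, add them to $S_i'$. Otherwise choose $\ell$ consecutive inner vertices which, together with the subtrees hanging from them, comprise at most $2\ell\sqrt M$ vertices. We call this subtree a \emph{link}.

Let the \emph{skeleton} $S_i$ be the enlarged set $S_i'$. The components which remain after deleting the skeleton and the links are the \emph{pieces}. Each piece has at most $M$ vertices and is adjacent to at most one link. It also has at most one neighbour in $S_i$, its \emph{anchor}. The skeleton and the links of $F_i$ have $O(\sqrt\eps n)$ vertices in total.

\step{2}{Random embeddings}
We now root afresh. Root each component of $F_i[S_i]$ arbitrarily. Root each piece at the neighbour of its anchor, and regard the anchor as the parent of this root. A piece without an anchor is rooted arbitrarily. Vertices are always embedded after their parents. To \emph{sample} $x\in F_i$, we choose $\phi(x)$ according to $P_i(\phi(x'),\cdot)$ if $x$ has a parent $x'$, and according to $\pi_x$ otherwise. In both cases we condition on avoiding a set of excluded vertices.

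First sample the skeletons $S_1,\dots,S_s$ in turn. Exclude the vertices already used by the current skeleton, and those which would make us reuse an edge. Abort if, after some skeleton, the used edges have maximum degree above $\eps_1n$.

Given the skeletons, we define a random embedding of each piece on its own by sampling its vertices. Here we exclude $\phi(S_i)$, the earlier vertices of the same piece, and the vertices which would make us use a skeleton edge. Every step excludes $O(\eps_1n)$ vertices, so the conditioning multiplies the probability of any other vertex by $1+O(\eps_1)$.

For a vertex $y$ in a piece, let $\tau_y$ be the distribution it would have without any conditioning. Thus $\tau_y=P_i^d(\phi(x),\cdot)$ if $y$ has distance $d$ from the anchor $x$, and $\tau_y=\pi_y$ if there is no anchor. We claim that for $x\in S_i$ and $u\in U_i$,
\begin{equation}\label{eq:skel}
\Pro[\phi(x)=u\mid\text{earlier skeletons}]=\pi_x(u)\pm O(\eps_2/n),
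\end{equation}
and that for $y$ in a piece of $F_i$,
\begin{equation}\label{eq:piece}
\Pro[\phi(y)=u\mid\text{all skeletons}]=\tau_y(u)\pm O(\eps_2/n).
\end{equation}
In \eqref{eq:piece} there are two exceptions, in which the probability is $0$: when $u\in\phi(S_i)$, and when $y$ is a root whose anchor is joined to $u$ by a skeleton edge.

To see this, let $k=\lceil1/\eps_2\rceil$. Along $k$ consecutive generations the process can be coupled with the unconditioned walk, with failure probability $O(k\eps_1)=O(\eps_2)$. If a vertex has more than $k$ randomly placed ancestors, we start the coupling at its $k$th ancestor and use Proposition~\ref{prop:linked}(iii). So the distributions in \eqref{eq:skel} and \eqref{eq:piece} are within total variation distance $O(\eps_2)$ of $\pi_x$ and $\tau_y$.

Apply this to the parent and take one more step. All transition probabilities are $O(1/n)$, so we obtain the pointwise estimates, apart from the effect of $u$ being excluded. Each sampled vertex lands on any given vertex with probability $O(1/n)$. So, outside the two exceptions, $u$ is excluded with probability $O(\eps_1)$. This proves the claim.

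\step{3}{Choosing the skeletons}
Let $\mathcal A$ consist of the following functions on the vertices of the forests: the restriction of $g$ to the forests indexed by $I$, for each $I\in\cI$; the degree function; and the function which counts the links adjacent to a vertex outside the links. Each $a\in\mathcal A$ is at most $\Delta$ and has total at most $2n$ on each forest.

For an edge $uv$ of $H$ let
\[
\mathrm{ld}(uv)=\sum_y\big(\tau_{y'}(u)P_i(u,v)+\tau_{y'}(v)P_i(v,u)\big).
\]
The sum is over all vertices $y$ in pieces which have a parent $y'$, and $i$ is the index of the forest containing $y$. If $y'$ is an anchor, then $\tau_{y'}$ is the point mass at $\phi(y')$.

By Lemma~\ref{lem:conc}, the following hold with high probability.
\begin{enumerate}[label=\rm(S\arabic*)]
\item We do not abort. Each vertex lies in at most $\eps_1n$ of the sets $\phi(S_i)$. The pieces anchored at any given vertex of $V$ have $O(n)$ vertices in total.
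\item $\mathrm{ld}(e)\le1-\xi+O(\eps_2)$ for every edge $e$ of $H$.
\item For all $a\in\mathcal A$ and $u\in V$,
\[
\sum_{x\text{ in skeletons}}a(x)\mathbf 1[\phi(x)=u]+\sum_{y\text{ in pieces}}a(y)\tau_y(u)=\sum_{\text{all }x}a(x)\pi_x(u)\pm O(\eps_2n).
\]
\item For $Q\in\cQ$, the weight of $S_i$ mapped into $Q$ is at most $g(S_i)\max_uP_i(u,Q)+O(\eps_2n)$. Whenever $|I|\le|Q|$, the weight of $\bigcup_{i\in I}S_i$ mapped into $Q$ is at most $(4\eta^{-3}|Q|+\nu n)|Q|$.
\end{enumerate}
Indeed, for (S1) and (S4) we add up the contributions of single skeleton vertices, each of which is at most $M\Delta=O_\eps(n^{1-c})$. The failure probability in the last statement is at most $2\exp(-\nu n^c|Q|)$, which allows a union bound over all $I$ and $Q$.

For (S2) and (S3) we add up the contributions of whole forests. These are $O(\Delta/n)$ and $O(\Delta)$, respectively, and \eqref{eq:skel} gives their conditional expectations. In (S2) we use (a1) and the fact that the stationary walk maps a given edge of $F_i$ to $e$ with probability $w_i(e)/w_i(H_i)$. In (S3) the links contribute only $O(\sqrt\eps n)$ to the right-hand side.

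We need one more property. Fix $i$ and $v\in U_i$. Let $Y$ be the set of vertices in pieces of $F_i$ whose distance $d(y)$ from the anchor is less than $t$. For $y\in Y$ and $d\ge d(y)$, put $h_d(y)=P_i^d(\phi(y_d),v)$ if $y$ has a $d$th ancestor $y_d$. Put $h_d(y)=\pi_y(v)$ otherwise.

For fixed $d<t$, view $\sum_{y:\,d(y)\le d}h_d(y)$ as a sum over the skeleton vertices $y_d$, in the order in which they are sampled. Each of them contributes $O(\Delta^d/n)=O(n^{-c})$. The conditional expectation of $h_d(y)$ is at most $(1+O(\eps_1))h_{d+1}(y)$. Apply Lemma~\ref{lem:conc} for $d=1,\dots,t-1$ and note that $h_{d(y)}(y)=\tau_y(v)$. This shows that with high probability
\begin{enumerate}[label=\rm(S\arabic*),start=5]
\item $\sum_{y\in Y}\tau_y(v)\le\sum_{y\in Y}h_t(y)+O(\eps_2)$ for all $i$ and $v$.
\end{enumerate}
Fix skeletons satisfying (S1)--(S5).

\step{4}{Embedding most pieces}
Define a hypergraph whose vertices are the pieces, the pairs $(i,v)$ with $v\in U_i$, and the edges of $H$. Each possible embedding of a piece of $F_i$ gives a hyperedge. It consists of the piece, the pairs $(i,v)$ for the vertices $v$ it uses, and the edges it uses, including the edge to the anchor. The weight of this hyperedge is the probability of the embedding.

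We check the conditions of Corollary~\ref{cor:frac}. Each piece has total weight $1$. By \eqref{eq:piece} and (S2), an edge $e$ has total weight at most $\mathrm{ld}(e)+O(\eps_2)\le1$.

Next consider $(i,v)$. We may assume that $v\notin\phi(S_i)$, since otherwise its weight is $0$. Let $p=(1-\eta)/|F_i|$. By (a2) and stationarity, $\pi_y(v)\le(1+o(1))p$. Hence $h_t(y)\le(1+o(1))p$ for all $y\in Y$. A vertex $y\in Y$ lands on $v$ with probability at most $(1+O(\eps_1))\tau_y(v)$. Any other vertex of a piece lands on $v$ with probability at most $(1+O(\eps_1))p$. To see this, condition on its $t$th ancestor, which cannot be at $v$, or use $\pi_y$ if there is no such ancestor. So by (S5) the weight of $(i,v)$ is at most $1-\eta+O(\eps_2)\le1$.

Finally, prescribing $j$ vertices of a piece's image has probability $O_\eps(n^{-j})$. Each piece has at most one edge at its anchor, and at most $\Delta$ pieces of a given forest are anchored at any given vertex. It follows that each pair has weight $O_\eps(\Delta/n)\le n^{-c/2}$.

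We apply Corollary~\ref{cor:frac} with $r=M^3$ and $\zeta=\eps$, testing the following quantities:
\begin{itemize}
\item the total order of the matched pieces of each forest;
\item the number of matched pieces anchored at each vertex;
\item the $a$-weight placed on $u$, for $a\in\mathcal A$ and $u\in V$;
\item the $g$-weight of $F_i$ placed in $Q$, for all $i$ and $Q\in\cQ$.
\end{itemize}
The matching extends the skeletons to a packing of all matched pieces. The unmatched pieces of each forest have at most $\eps n$ vertices, and at most $\eps n$ unmatched pieces are anchored at any vertex.

By (S1), the two exceptions in \eqref{eq:piece} cost only $O(\eps_1n)$ in (S3). Indeed, the first concerns at most $\eps_1n$ forests, each of which contributes $O(1)$. The second concerns at most $\eps_1n$ edges at $u$. Each of these contributes $O(1)$ too, because $a(y)$ is at most one more than the order of the piece containing $y$. So for the vertices embedded so far,
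\begin{equation}\label{eq:weights}
\sum_{x:\,\phi(x)=u}a(x)=\sum_{\text{all }x}a(x)\pi_x(u)\pm O(\eps_2n)\qquad(a\in\mathcal A,\ u\in V).
\end{equation}

\step{5}{Completing the packing}
Each component of what remains is an unmatched piece, or a link together with at most two unmatched pieces. Take their embedded neighbours as pins. By Step 4 and \eqref{eq:weights}, the conditions of Lemma~\ref{lem:extend} hold with $\theta=O(\eps_2)$. So we can embed the remaining vertices of $F_i$ into $Z_i$ using edges of $H^*$, with $O(\sqrt{\eps_2}n)$ such edges and vertices at any host vertex.

All these vertices have $g$-weight at most $1$. So (A2) follows from \eqref{eq:weights}, and (A3) follows from (S4) and the last test in Step 4. Vertices outside the skeletons contribute at most $|I||Q|$ to (A4), so (A4) follows from (S4). For the degree function, the sum on the right of \eqref{eq:weights} equals $\sum_{e\ni u}\sum_ie(F_i)w_i(e)/w_i(H_i)$. By (a1) this is at least $(1-3\xi)d_H(u)$, which gives (A1).
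\end{proof}

\section{Absorbing with leaves}\label{sec:leaves}

Here we obtain exact decompositions when many trees have many leaves. The lemma also covers two sets of additional arcs. In the proof of Theorem~\ref{thm:GH}, these will be the bad edges and the edges at exceptional vertices.

\begin{lemma}\label{lem:leaves}
Suppose $1/n\ll\mu\ll\lambda,\alpha,c,\eta,1/\ell,1/t$, where $t\ge2$, and let $m\le n$. Let $H$ be an $(\ell,\eta,n)$-linked graph on a subset $V$ of an $n$-element set $V^+$. Let $E_1,E_2$ be sets of arcs on $V^+$ with tails in $V$, such that $H\cup E_1\cup E_2$ is a simple graph and $\Delta(E_1)\le\mu n$.

Let $\cT$ be a family of trees with $e(\cT)=e(H)+|E_1|+|E_2|$, each satisfying $\eta n\le e(T)\le m$ and $\Delta(T)^{t-1}\le n^{1-c}$. Suppose that at least $\alpha|\cT|$ of them have at least $\lambda n$ leaves, and that one of the following holds.
\begin{enumerate}[label=\rm(\alph*)]
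\item $E_2=\emptyset$, and $mP_H^t(u,v)\le1-\alpha$ for all $u,v\in V$.
\item $t=2$, all trees are isomorphic, and there is a set $X\subseteq V^+$ of at most $\mu n$ vertices such that
\begin{itemize}
\item $X\cap V$ is independent in $H$, and $d_H(u)\ge2m-\mu n$ for all $u\in V\sm X$;
\item $|N_H(u)\cap N_H(z)|\le0.51\,d_H(u)$ for all $z\in X\cap V$ and $u\in V\sm\{z\}$;
\item all arcs of $E_2$ go from $V\sm X$ to $X$, and each $z\in X$ receives at most $1.01m$ of them from each side.
\end{itemize}
\end{enumerate}
Then $H\cup E_1\cup E_2$ decomposes into $\cT$.
\end{lemma}

\begin{proof}
In case (a) put $X=\emptyset$. Choose constants with
\[
\mu\ll\eps\ll\nu\ll\xi\ll\rho'\ll\rho\ll f\ll\lambda,\alpha,c,\eta,1/\ell,1/t .
\]
Implicit constants depend only on $f$ and the parameters to its right. Write $\cT=\{T_1,\dots,T_s\}$.

It suffices to treat the following situation. There is a set $I\subseteq[s]$ of size at least $\alpha s/2$, with $I=[s]$ in case (b). For $i\in I$, the tree $T_i$ has $\lambda n$ \emph{marked} leaves, and at most $\eps n$ of its vertices are adjacent to more than one marked leaf. Indeed, if a tree with $\lambda n$ leaves does not admit such a marking, then it has $\eps n$ leaves with distinct neighbours. If this happens for most of these trees, we mark those leaves and run the proof with $\eps$ in place of $\lambda$.

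\step{1}{Random choices}
Independently put each edge of $H$ into $R$, $R'$ or $H^*$ with probabilities $\rho$, $\rho'$ and $\xi$, and into $H^0$ otherwise. Orient $R$ uniformly at random. Choose one of the colourings of each tree at random.

Call each tree \emph{outer} with probability $3/5$. Independently put each $v\in V^+$ into $Z_i$, $Y_i^1$ or $Y_i^2$ with probability $f$ each. If $v$ is put into none of these, it goes to $Y_i^3$ if $v\in X$ and $T_i$ is outer, and to $U_i$ otherwise. Intersect $Z_i$ and $U_i$ with $V$. The probability that $v\in V$ lies in $U_i$ is $p(v)=1-3f$ for $v\notin X$, and $p(v)=\frac25(1-3f)$ for $v\in X$. Let $H_i=H^0[U_i]$, with weights $w_i(uv)=1/(p(u)p(v))$.

For each $i\in I$ delete $\sigma$ marked leaves from $T_i$, which we call \emph{spare}. Let $F_1,\dots,F_s$ be the resulting trees. We choose $\sigma$, after the edges have been split but before the other choices, so that $\sum_ie(F_i)=(1-2\xi)e(H^0)\pm s$. Then $\sigma|I|=(\rho+\rho'\pm4\xi)e(H)$, so $\sigma=\Theta(\rho n)$. Let $g(x)$ be the number of spare leaves at $x$.

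With high probability all degrees, codegrees and linkedness parameters are as expected. In particular, $w_i(H_i)=(1\pm O(\mu))e(H^0)$, and each $u\in U_i$ has weighted degree $(1\pm O(\mu))d_{H^0}(u)/p(u)$. The $H_i$ are linked with a parameter that depends only on $\eta$ and $\ell$. Since $w_i(e)$ has mean $1$, condition (a1) of Lemma~\ref{lem:approx} holds as well.

In case (a) we have $P_i\le(1+4f)P_H$ entrywise, which gives (a2). In case (b), $P_i(x,v)\le0.53/m$ if $x,v\notin X$. Since $P_i(u,X)=O(\mu)$, we get $P_i^2(u,v)\le0.6/m$ for $v\notin X$. For $v\in X$ and $u\ne v$, we have $P_i(x,v)\le1.32/m$ for all $x$, while $P_i(u,N_H(v))\le0.52$. So $P_i^2(u,v)\le0.7/m$, and again (a2) holds.

\step{2}{Embedding all but the spare leaves}
Apply Lemma~\ref{lem:approx} to $H^0$ and $H^*$. Let $\cQ$ consist of the inneighbourhoods in $R$ and in $E_2$. Let $\cI$ consist of $I$ and of its subsets defined by prescribing the membership of one or two vertices in the sets $Y_i^j$.

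A spare leaf \emph{waits at} $u$ if its neighbour has been mapped to $u$. Put
\[
D(u)=\frac{\sigma|I|\,d_H(u)}{2e(H)}=\frac{(\rho+\rho')d_H(u)}2\pm2\xi n .
\]
For each set in $\cI$, the right-hand side of (A2) is a sum of independent bounded terms, one for each tree. So it is concentrated over the choices in Step 1. Hence we may assume the following, each with error at most $2\nu n$.
\begin{enumerate}[label=\rm(L\arabic*)]
\item The number of spare leaves waiting at $u$ is $D(u)$.
\item For $j\in\{1,2\}$ and $v\ne u$, the number of these from trees with $v\in Y_i^j$ is $fD(u)$. For distinct $v,v'\ne u$, the number from trees with $v,v'\in Y_i^2$ is $f^2D(u)$.
\item For $u\notin X$ and $z\in X$, the number from trees with $z\in Y_i^3$ is $\frac35(1-3f)D(u)$.
\end{enumerate}

Let $J$ consist of the unused edges of $H^0\cup H^*$, oriented arbitrarily. Then $\Delta(J)\le6\xi n$. Let $b(u)$ be the number of spare leaves waiting at $u$, minus the outdegree of $u$ in $R\cup J\cup E_1\cup E_2$. There are as many spare leaves as uncovered edges, so $\sum_ub(u)=e(R')$. Also $b(u)=d_{R'}(u)/2\pm O(\xi n)$ by (L1).

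By Proposition~\ref{prop:linked}(iv) we can orient $R'$ with outdegrees $b(u)$. Now the outdegree of every vertex equals the number of leaves waiting there. It remains to assign the arcs to these leaves so that no tree receives a vertex twice.

\step{3}{Covering $E_2$}
This step is only needed in case (b). Consider the vertices $z\in X$ in turn, and let $Q$ be the inneighbourhood of $z$ in $E_2$. We have $|I|\ge e(H)/m$, so $D(u)\ge0.99\sigma$ for all $u\in Q$. By (L3), each $u\in Q$ has at least $0.57\sigma$ unplaced leaves from trees with $z\in Y_i^3$.

Such a tree is outer, so $U_i\cap X=\emptyset$ and $\max_uP_i(u,Q)\le0.52$. By (A3) it has at most $0.53\sigma$ leaves waiting in $Q$. Hall's theorem therefore matches the vertices of $Q$ to distinct trees of this kind, each with an unplaced leaf waiting at its partner. We map these leaves to $z$.

\step{4}{Covering $J\cup R'\cup E_1$}
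This graph has maximum degree at most $2\rho'n$. Consider the vertices $v\in V^+$ in turn, and let $Q$ be the inneighbourhood of $v$ in this graph. By (L2), each $u\in Q$ has $\Omega(\rho n)$ unplaced leaves from trees with $v\in Y_i^1$.

By (A4), for each $Q'\subseteq Q$, any set of fewer than $|Q'|$ trees has only $O(\rho'n)|Q'|$ leaves waiting in $Q'$. As $\rho'\ll\rho$, Hall's condition holds again. So we can cover the arcs into $v$ by leaves from distinct trees with $v\in Y_i^1$.

\step{5}{Covering $R$}
Exactly $D_u:=d^+_R(u)=\Theta(\rho n)$ leaves still wait at $u$. Let $B_u$ be the bipartite graph between these leaves and $N_R^+(u)$, in which a leaf of $T_i$ is joined to $v$ if $v\in Y_i^2$. By Step 1 and (L2), all degrees in $B_u$ are $fD_u\pm O(\rho'n)$, and all codegrees on the side $N_R^+(u)$ are $f^2D_u\pm O(\rho'n)$.

Thus for every $B\subseteq N_R^+(u)$, the sum of $(|N(x)\cap B|-f|B|)^2$ over all leaves $x$ is at most $O(\rho'n)|B|^2+D_u|B|$. Hence any two sets $A,B$ in opposite classes, each of size at least $fD_u/2$, span more than $f|A||B|/2$ edges. It follows from Hall's theorem that
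\begin{equation}\label{eq:robust}
\begin{minipage}{0.85\textwidth}\em
$B_u$ still has a perfect matching after deleting any subgraph of maximum degree at most $f^2D_u/10$.
\end{minipage}
\end{equation}

We treat the vertices $u$ in turn. An edge of $B_u$ from a leaf of $T_i$ to $v$ is \emph{blocked} if $T_i$ has already used $v$ in this step. Suppose that the blocked edges have maximum degree at most $f^2D_u/20$. Then \eqref{eq:robust} gives $f^2D_u/20$ disjoint perfect matchings which avoid them. We choose one uniformly at random and embed the leaves accordingly. So any given leaf is mapped to any given vertex with probability $O(1/(\rho n))$.

It remains to show that with high probability the supposition always holds. Fix $u$ and $v\in N_R^+(u)$. When we treat another inneighbour of $v$, the number of blocked edges of $B_u$ at $v$ grows by at most $g_i(u)\le n^{1-c}$, where $T_i$ is the tree which receives $v$. By (A3), the conditional expectations of these increments sum to at most
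\[
O\Big(\frac1{\rho n}\Big)\sum_ig_i(u)\,g_i(N_R^-(v))\le O\Big(\frac1{\rho n}\Big)\cdot O(\rho n)\cdot O(\rho\sigma)=O(\rho^2n).
\]
Next fix $u$ and $i$. When we treat $u'\ne u$, the tree $T_i$ uses at most $g_i(u')\le n^{1-c}$ vertices of $N_R^+(u)$. Since $|N_R^+(u)\cap N_R^+(u')|\le\rho^2n$, the conditional expectations sum to at most $\sigma\cdot\rho^2n\cdot O(1/(\rho n))=O(\rho^2n)$.

By Lemma~\ref{lem:conc}, with high probability all blocked degrees remain $O(\rho^2n)\le f^2D_u/20$. Since the sets $U_i,Z_i,Y_i^1,Y_i^2,Y_i^3$ are disjoint, every tree has been embedded injectively.
\end{proof}

\section{Absorbing with bare paths}\label{sec:paths}

We now turn to trees with few leaves. This time the exceptional vertices lie outside $H$, and we cover their edges in pairs.

\begin{lemma}\label{lem:paths}
Suppose $1/n\ll\mu,\lambda\ll\alpha,c,\eta,1/\ell,1/t$, where $t\ge2$. Let $H$ be an $(\ell,\eta,n)$-linked graph on $V$ with $q\in\{1,2\}$ sides, and suppose that $mP_H^t(u,v)\le1-\alpha$ for all $u,v\in V$. Let $X$ be a set of at most $\mu n$ vertices outside $V$, and let $E$ be a set of edges between $X$ and $V$.

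Let $\cT$ be a family of trees with $e(\cT)=e(H)+|E|$, each satisfying $\eta n\le e(T)\le m$ and $\Delta(T)^{t-1}\le n^{1-c}$. Assume that
\begin{enumerate}[label=\rm(\roman*)]
\item at most $\alpha|\cT|/10$ of the trees have $\lambda n$ or more leaves;
\item $|\cT|\ge(1+\alpha)q|W|/2$ for each side $W$;
\item each $z\in X$ has an even number of neighbours in each side, and at most $1.2|\cT|$ in total.
\end{enumerate}
Then $H\cup E$ decomposes into $\cT$.
\end{lemma}

\begin{proof}
Choose constants with
\[
\mu,\lambda\ll1/L\ll\nu\ll\xi\ll\rho_0\ll\gamma\ll1/K\ll\theta\ll\rho\ll\beta\ll f\ll\alpha,c,\eta,1/\ell,1/t .
\]
Unless indicated otherwise, implicit constants depend only on $\alpha,c,\eta,\ell,t$.

\step{1}{Preparing the host}
For $j\ge1$ let $n_j=2^{1-j}\gamma n$, and let $\Lambda$ be minimal with $n_\Lambda\le n^{c/2}$. Independently put each vertex into $B_j$ with probability $n_j/(2n)$, for $1\le j\le\Lambda$, and into $B_0$ otherwise. Let $A_j=B_j\cup\dots\cup B_\Lambda$. We may assume that for all $j\ge1$ we have $|A_j|\le2n_j$, and $H$ is $(\ell,\eta',n_j)$-linked through $B_j$, where $\eta'=2^{-\ell}\eta$.

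For $0\le j<\Lambda$, let $R_j$ be a random subgraph of $H[B_j,B_{j+1}]$, with edge probability $\rho_0$ if $j=0$ and $\rho$ otherwise. We may assume that all its degrees are close to their expectations.

For each $j<\Lambda$ and $v\in B_j$, choose a \emph{parity path} $vv'v''$ in $H$ with $v',v''\in B_{j+1}$. Choosing greedily, we can make these paths edge-disjoint from each other and from all the $R_j$, with each vertex lying on $O_\gamma(1)$ of them.

\step{2}{Preparing the trees}
Call a tree \emph{thin} if it has fewer than $\lambda n$ leaves. A thin tree is the union of fewer than $2\lambda n$ maximal bare paths. Delete the interiors of those of length at least $4\ell$. The components that remain have $O(\lambda n)$ vertices in total. At least two of them meet only one deleted path, and each of these contains a leaf of the tree.

Extend two such components by $\ell+1$ edges along their deleted paths. We call the resulting disjoint subtrees the \emph{ends} of the tree, and the last vertex added to an end its \emph{top}. In each end, mark a leaf of the tree and call its neighbour the \emph{support}. The support has distance at least $\ell$ from the top. Outside its ends, a thin tree has at least $\eta n/(2L)$ vertex-disjoint bare paths of length $L+2\ell$.

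Set aside disjoint families $\cT_0,\dots,\cT_{\Lambda-1}$ of thin trees, with $|\cT_0|=fn$ and $|\cT_j|=K^2n_j$ for $j\ge1$. Choose the colourings of all trees at random. We now assign four kinds of tasks.

\emph{Final leaves.} Choose integers $b(u)=d_{H[B_\Lambda]}(u)/2\pm O(\beta n_\Lambda)$ for $u\in B_\Lambda$, with sum $N_\Lambda=e(H[B_\Lambda])-\lceil\beta n_\Lambda^2\rceil$. Set aside a family $\cT_\Lambda$ of $N_\Lambda$ further thin trees. Map one support from each into $B_\Lambda$, respecting the colourings, so that $u$ receives $b(u)$ of them. The trees in $\cT_0\cup\dots\cup\cT_\Lambda$ are called \emph{special}. There are at most $2fn$ of them. The other thin trees are called \emph{ordinary}, and there are at least $(1-\alpha/5)|\cT|$ of these.

\emph{Edges at $X$.} By (iii) we can split $E$ into paths $uzu'$, where $z\in X$ and $u,u'$ lie in the same side. Assign these paths to ordinary trees so that the paths of each tree are vertex-disjoint. This can be done greedily, since $z$ lies on at most $0.6|\cT|$ paths and each vertex of $V$ lies on at most $\mu n$. For each path assigned to a tree, choose a bare path of length $L+2\ell$ in that tree. Map two consecutive edges of it, at distance at least $\ell$ from both endvertices, onto the assigned path, respecting the colouring.

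\emph{Parity leaves.} By (ii) and the random colouring, the ordinary trees have at least $(1+\alpha/2)\max_W|W|$ supports coloured with each side. So we can greedily assign to each parity path $vv'v''$ its own support from an ordinary tree, and map this support to $v'$. We do this so that all parity paths and paths $uzu'$ assigned to the same tree are vertex-disjoint. The marked leaf will later be mapped to $v$ or to $v''$. Let $W_i$ be the set of vertices of $V$ on the paths assigned to the tree $T_i$. Then $|W_i|\le3\mu n$, and each vertex lies in at most $2\mu n$ of the sets $W_i$.

\emph{Slots.} A \emph{slot} consists of the middle $L$ edges of a bare path of length $L+2\ell$. For $0\le j<\Lambda$ we choose $t_j$ slots, distributed as evenly as possible over the trees in $\cT_j$. We map their endvertices into $B_{j+1}$, injectively within each tree and respecting the colourings, so that each vertex receives $O(t_j/n_{j+1})$ of them. For $j=\Lambda-1,\dots,1$ we choose $t_j$ so that
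\begin{equation}\label{eq:Nj}
N_j:=N_{j+1}+t_jL+|B_j|=e(H[A_j])-\beta n_j^2\pm L .
\end{equation}
Thus $t_j=\Theta(n_j^2/L)$. The number $t_0$ is chosen in the next step.

\step{3}{Embedding all but the slots and the chosen leaves}
Obtain $F_i$ from $T_i$ by deleting the interiors of all bare paths chosen in Step 2, and every end whose support has been mapped, except for its top. From $H$ delete $H[A_1]$, $R_0$ and the edges of all parity paths. Put each remaining edge into $H^*$ with probability $\xi$, and into $H^0$ otherwise. Choose $t_0$ so that $\sum_ie(F_i)=(1-2\xi)e(H^0)\pm2L$. By \eqref{eq:Nj} for $j=1$, this gives $t_0L=\beta n_1^2\pm O(\rho_0n^2)$. So all trees have enough bare paths for their tasks.

Independently for all $i$, put each vertex into $Z_i$ or $Y_i$ with probability $f$ each, and into $U_i$ otherwise. Then remove $A_1\cup W_i$ from $Z_i$ and $Y_i$. Remove $W_i$ from $U_i$, and also remove $A_1$ from $U_i$ if $T_i$ is special. Let $H_i=H^0[U_i]$.

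Let $x=O(f)$ be the total number of edges in the forests $F_i$ coming from special trees, divided by $e(H^0[B_0])$. Give weight $1$ to the edges inside $B_0$, and weight $(1-2\xi)/(1-2\xi-x)$ to the edges between $B_0$ and $A_1$. With high probability the following estimates hold for the sum in (a1), up to an error of $O(\mu)$. On an edge inside $B_0$, the special trees contribute $x$ and the others contribute $1-2\xi-x$. On an edge meeting $A_1$, the non-special trees contribute $1-2\xi$. So (a1) holds. Also $P_i\le(1+O(f))P_H$, so (a2) holds. We may further assume that any two vertices of $B_0$ lie in $Y_i$ for at least $f^2|\cT_0|/2$ of the trees in $\cT_0$.

Apply Lemma~\ref{lem:approx} to $H^0$ and $H^*$. Here $g$ is the indicator function of the vertices of $F_i$ which are incident to deleted edges, so $g(F_i)=O(n/L)$. By (A2), each vertex receives at most $2\nu n$ such vertices. The supports mapped to any vertex have total degree $O_\gamma(n^{1-c/2})$.

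So we can apply Lemma~\ref{lem:extend}, with parameter $O(\nu)$, to the unused parts of $H^*$ and of the sets $Z_i$. We use it to embed the ends, apart from their marked leaves. We also use it to embed the paths which join $F_i$ to the slots and to the paths $uzu'$. Now $E$ is covered. The only things not yet embedded are the interiors of the slots, the parity leaves and the final leaves.

\step{4}{The iteration}
We perform rounds $j=0,\dots,\Lambda-1$. In round $j$ we embed the slots of $\cT_j$ and the parity leaves for $B_j$. At the start of round $j$ the following will hold.
\begin{equation}\label{eq:inv}
\begin{minipage}{0.85\textwidth}\em
All uncovered edges lie inside $A_j$. They include all of $H[A_{j+1}]$, all of $R_j$, and the edges $vv'$ with $v\in B_j$.
\end{minipage}
\end{equation}
This is true for $j=0$. Let $\cE_j$ be the set of uncovered edges which meet $B_j$. The number of uncovered edges equals the number of tree edges not yet embedded, which is $t_jL+|B_j|+N_{j+1}$. So \eqref{eq:Nj} and \eqref{eq:inv} give
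\begin{equation}\label{eq:count}
t_jL=|\cE_j|+\beta n_{j+1}^2\pm O(|B_j|+L).
\end{equation}

\emph{Splitting $\cE_j$ into paths.} Let $\cE_j'$ be obtained from $\cE_j$ by removing $R_j$ and the edges $vv'$ with $v\in B_j$. If $j=0$, then $\Delta(\cE_0')\le6\xi n$, and we regard each edge of $\cE_0'$ as a path.

Suppose $j\ge1$. For as long as possible, remove from $\cE_j'$ a path of length $K$ which avoids the set $S$ of vertices that are already endvertices of $\theta n_j$ removed paths. At most $2n_j^2/K$ paths are removed, so $|S|\le\theta n_j$. What remains outside $S$ has no path of length $K$. It is therefore $K$-degenerate, and can be oriented with outdegrees at most $K$. Orient the remaining edges which meet $S$ towards $S$. At each vertex, pair the incoming edges into paths of length two, leaving at most one edge as a path of its own. This splits $\cE_j'$ into paths of length at most $K$, and each vertex is an endvertex of at most $3\theta n_j$ of them.

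In both cases, extend each path at each endvertex in $B_j$ by an unused edge of $R_j$ leading to a new vertex. This is possible since $\xi\ll\rho_0,\gamma$ and $\theta\ll\rho$.

Now consider $v\in B_j$. If an even number of edges of $R_j$ at $v$ are still unused, map its parity leaf to $v$. Otherwise map the parity leaf to $v''$, and add $vv'$ to these unused edges. In either case, pair the unused edges at $v$ into paths of length two.

We call all the paths obtained \emph{items}. They partition the uncovered edges of $\cE_j$. Each item has length at most $K+2$ and has both endvertices in $A_{j+1}$. Each vertex is an endvertex of at most $4\rho n_{j+1}$ items, so there are at most $4\rho n_{j+1}^2$ items. If $j=0$, then each item has at most two vertices in $B_0$.

\emph{Assigning items to slots.} The \emph{cost} of an item is its length plus $\ell+1$. We assign the items to slots one by one, so that each slot receives total cost at most $L-\ell$. We require the items of a tree to be disjoint from each other and from the images of the endvertices of its slots. If $j=0$, we also require their vertices in $B_0$ to lie in the set $Y_i$ of that tree. Call a slot \emph{full} if it has received cost more than $L-K-2\ell-3$.

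Suppose $j\ge1$. By \eqref{eq:count}, the total cost is at most $t_jL-\beta n_{j+1}^2/2$. So a proportion $\Omega(\beta)$ of the slots is never full. Each vertex lies on at most $2n_j$ items. So disjointness rules out $O(Kn_j)$ trees for any given item, and these contain a proportion $O(1/K)$ of the slots. Hence a suitable slot always exists.

Suppose $j=0$. Each vertex lies on $O(\rho_0n)$ items, and the total cost is $O(\rho_0n^2)$. So the slots which are full or ruled out by disjointness form a proportion $O_\gamma(\rho_0)$. A proportion at least $f^2/4$ of the slots meets the condition on $Y_i$. Again a suitable slot exists.

\emph{Joining up.} Lay out the items of each slot along it. Precede each item by a gap of length $\ell$ or $\ell+1$, whichever respects the colouring. The final gap then has length at least $\ell$. A special tree has so far used no vertex of $A_1$ other than the endvertices of its slots. So this extends its embedding injectively.

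We fill the gaps using Lemma~\ref{lem:extend}, with $n_{j+1}$ in place of $n$ and with parameter $2\beta$. The host consists of the uncovered edges inside $A_{j+1}$, except for $R_{j+1}$ and the edges $vv'$ with $v\in B_{j+1}$. Each tree uses the vertices of $B_{j+1}$ which do not lie on its items. To check the conditions, note that by \eqref{eq:count} the gaps have $(1+o(1))\beta n_{j+1}^2$ edges in total. The slots of a single tree have at most $\beta n_{j+1}$ vertices, and at most $5\rho n_{j+1}$ gaps end at any given vertex.

Every edge used meets $B_{j+1}$. So \eqref{eq:inv} holds for $j+1$ if $j+1<\Lambda$. The edges used inside $A_{j+1}$ have maximum degree $O(\sqrt\beta\,n_{j+1})$.

\step{5}{The final leaves}
After the last round there are exactly $N_\Lambda$ uncovered edges. They form a graph obtained from $H[B_\Lambda]$ by deleting a subgraph of maximum degree $O(\sqrt\beta\,n_\Lambda)$. By Proposition~\ref{prop:linked}(iv), it has an orientation with outdegrees $b(u)$. Each tree in $\cT_\Lambda$ has used just one vertex of $B_\Lambda$, the image of its support. So we may map the $b(u)$ final leaves whose supports are at $u$ to the outneighbours of $u$, in any order.
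\end{proof}

\section{The structure of dense graphs}\label{sec:structure}

The next lemma is a variant of the robust component structure of K\"uhn, Lo, Osthus and Staden~\cite{KLOS}. We include a short proof of the form we need.

\begin{lemma}\label{lem:structure}
Let $k=\lceil4/\alpha\rceil+1$, and suppose $1/n\ll\mu_0\ll\dots\ll\mu_k\ll\alpha$. Let $G$ be a graph on $n$ vertices with $\delta(G)\ge\alpha n$. Then there are $j<k$, a set $X$ of at most $2\sqrt{\mu_j}\,n$ vertices, and a spanning subgraph $G'$ of $G-X$ with the following properties. Every $v\notin X$ satisfies $d_{G'}(v)\ge d_G(v)-3\sqrt{\mu_j}\,n$. Every component of $G'$ is $(\ell,\eta,n)$-linked, where $\ell$ and $\eta$ depend only on $\mu_{j+1}$ and $\alpha$.
\end{lemma}
\begin{proof}
For a graph $F$, let $r(F)$ be the number of components of the bipartite double cover $F\times K_2$ which are \emph{large}, meaning that they have at least $\alpha n/2$ vertices. Let $r_j$ be the maximum of $r(F)$ over all $F\subseteq G$ with $e(G)-e(F)\le\mu_jn^2$. Then $1\le r_0\le\dots\le r_k\le4/\alpha$. So $r_j=r_{j+1}$ for some $j$. Write $\mu=\mu_{j+1}$.

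Take a spanning subgraph $F$ attaining $r_j$. Let $X$ be the set of vertices which lose more than $\sqrt{\mu_j}\,n$ edges in passing from $G$ to $F$, and let $G'=F-X$. The bounds on $|X|$ and on the degrees are clear. All components of $G'\times K_2$ are large, and each large component of $F\times K_2$ contains one of them. So $r(G')\ge r_j$. Also $e(G)-e(G')\le\mu n^2/2$.

Let $C$ be a component of $G'\times K_2$, and partition it into $S$ and $S'$ with $|S|\le|S'|$. We claim that $e(S,S')\ge\mu n|S|/2$. If $|S|\le\alpha n/2$, this follows from the minimum degree. Otherwise suppose that it fails, and delete from $G'$ the at most $\mu n^2/2$ edges corresponding to this cut. Fewer than $\alpha n/2$ vertices of the double cover lose more than $\alpha n/4$ edges. So each of $S$, $S'$ and the other components still contains a large component. This gives $r_{j+1}>r_j$, a contradiction.

Thus $C$ has conductance at least $\mu/2$. By Cheeger's inequality (see~\cite{LP}), the second eigenvalue of $P_C$ is at most $1-\mu^2/8$. The spectrum is symmetric, since $C$ is bipartite. Let $\pi$ be the stationary distribution. Then $\pi(u)\ge\alpha/(4n)$ and $P_C^2(u,u)/\pi(u)=O_\alpha(1)$ for all $u$. The spectral expansion and the Cauchy--Schwarz inequality give
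\[
|P_C^\ell(u,v)-2\pi(v)|\le O_\alpha(1)\,(1-\mu^2/8)^{\ell-2}\,\pi(v)
\]
for even $\ell$ and $u,v$ in the same class of $C$. So $P_C^\ell(u,v)\ge\alpha/(4n)$ if $\ell$ is large in terms of $\mu$ and $\alpha$. Each walk has probability at most $(2/(\alpha n))^\ell$, so $u$ and $v$ are joined by at least $(\alpha/4)(\alpha/2)^\ell n^{\ell-1}$ walks of length $\ell$. Finally, two vertices in the same side of a component of $G'$ lift to the same class of a component of $G'\times K_2$.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

\subsection{Optimal packings in dense regular graphs}

\begin{proof}[Proof of Theorem~\ref{thm:GH}]
Let $G$ be $2m$-regular on $n\le m/\alpha$ vertices. By Lemma~\ref{lem:structure}, there are constants
\[
1/n\ll\mu\ll\kappa\ll\theta\ll\mu_*\ll\lambda\ll\eta,1/\ell,\alpha,c,
\]
a set $X$ of at most $\mu n$ \emph{exceptional} vertices, and a partition $V_1,\dots,V_p$ of the other vertices with the following property. Each $V_i$ carries an $(\ell,\eta,n)$-linked subgraph $G_i$ of $G$ with $\delta(G_i)\ge2m-\mu n$. We call the $G_i$ \emph{parts}, and their sides \emph{cells}. Note that $p\le1/\alpha$. Implicit constants depend only on $\alpha,\eta,\ell$.

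\step{1}{Clusters}
An exceptional vertex is \emph{attached} to each cell in which it has at least $\kappa n$ neighbours. Its \emph{home} is a cell in which it has the most neighbours, and it has at least $\alpha^2n/2$ there. Obtain $G_i^+$ from $G_i$ by adding every exceptional vertex whose home lies in $V_i$, together with its edges to its home. Then $G_i^+$ is $(\ell+2,\Omega(1),n)$-linked through $V_i$. The sets $V(G_i^+)$ partition $V(G)$.

Let $\cE_i$ consist of the edges of $G_i$ and all edges from exceptional vertices to the cells of $G_i$ to which they are attached. An edge lying in no $\cE_i$ is \emph{bad}. There are $O(\mu n^2)$ bad edges, and they form a graph of maximum degree $O(\kappa n)$.

Call two parts \emph{adjacent} if some exceptional vertex is attached to a cell of each. A \emph{cluster} is the union of the sets $V(G_i^+)$ over a component of this adjacency relation. All edges between different clusters are bad. Since all degrees in $G$ are even, an even number of edges leaves each cluster.

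In what follows we remove copies of $T$, and $G_i$ and $\cE_i$ always refer to the edges that remain. The minimum degree of $G_i$ will stay above $2m-\mu_*n$. So any subtree of $T$ can be extended greedily inside $G_i$.

\step{2}{Transferring edges within a cluster}
We claim the following. Suppose that $z\in X$ is attached to cells of two parts $G_i,G_j$ and still has $\kappa n/2$ neighbours in each of these cells. Let $0\le r<m$. Then $\cE_i\cup\cE_j$ contains $O(\log n)$ edge-disjoint copies of $T$ which together use exactly $r$ edges of $\cE_i$.

To prove this, we may assume $r\ge1$. Root $T$, and let $x$ be a lowest vertex with at least $r$ edges below it. Each branch below $x$ has at most $r$ edges, so some of these branches together have between $r/2$ and $r$ edges. Map $x$ to $z$. Embed the chosen branches greedily in $\cE_i$, and the rest of $T$ greedily in $\cE_j$, starting with the neighbours of $x$. Then repeat with the remaining value of $r$. These copies use $O(m^{1-c}\log n)=o(n)$ edges at any vertex, so the greedy embeddings succeed.

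Apply the claim along a spanning tree of the adjacency relation in each cluster, working from the leaves inwards. This has the following consequence.
\begin{equation}\label{eq:transfer}
\begin{minipage}{0.85\textwidth}\em
Let $k_1,\dots,k_p$ be integers such that the sum of $|\cE_i|+k_i$ over the parts of each cluster is divisible by $m$. Then by removing $O(\log n)$ copies of $T$ we can make every $|\cE_i|+k_i$ divisible by $m$.
\end{minipage}
\end{equation}

\step{3}{Trees with at least $\lambda n$ leaves}
Orient the bad edges so that each cluster has as many outgoing as incoming edges. Let $E_1^i$ be the set of bad edges with tail in $V(G_i^+)$. For a cluster $U$, the sum of $|\cE_i|+|E_1^i|$ over its parts is
\[
e(G[U])+e(U,V(G)\sm U)/2=m|U|.
\]
So by \eqref{eq:transfer} we may assume that every $|\cE_i|+|E_1^i|$ is divisible by $m$.

Obtain $H$ from $G_i^+$ by retaining each edge at an exceptional vertex with probability $1/2$. Let $E_2$ consist of the edges of $\cE_i$ not in $H$, directed towards $X$. We check that with high probability condition (b) of Lemma~\ref{lem:leaves} holds, with $\mu_*$ in place of $\mu$.

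The graph $H$ is $(\ell+2,\Omega(1),n)$-linked, and $X\cap V(H)$ is independent in it. An exceptional vertex $z$ has at most $m$ neighbours in any cell other than its home. It has at most $m+o(n)$ edges in $H$, and at most $m+o(n)$ edges of $E_2$ from its home. This gives the condition on $E_2$, and also $|N_H(u)\cap N_H(z)|\le0.51\,d_H(u)$ for $u\notin X$. For $u\in X\sm\{z\}$ the same inequality holds because the edges at $u$ and at $z$ were retained independently.

So Lemma~\ref{lem:leaves} decomposes $\cE_i\cup E_1^i$ into copies of $T$, for each $i$. This completes the proof in this case.

\step{4}{Trees with fewer than $\lambda n$ leaves: covering the bad edges}
Now $T$ has $\theta n$ vertex-disjoint bare paths of length $2\ell+6$. The \emph{position} of a vertex of $G$ is the side of $G_i^+$ which contains it. Sort the bad edges into $O(1)$ groups according to the positions of their endvertices. Split each group into $O(\kappa n)$ matchings of size at most $\theta n$. Halve each matching, and pair up the odd edges left over within each group. In this way all but $O(1)$ bad edges are partitioned into $O(\kappa n)$ pairs $(M,M')$ of matchings, where $M$ and $M'$ have equal size and lie in the same group.

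Consider such a pair, with positions $W$ and $W'$, which may coincide. Choose $|M|$ of the bare paths. Deleting their interiors splits $T$ into components. Colour these red and blue, so that each chosen path joins a red and a blue component. Also colour the vertices of $T$ properly with black and white. In each chosen path, select the one of its two middle edges whose endvertex nearer the red component is black. Extend the colours red and blue along each chosen path up to its selected edge.

We use two copies of $T$ for this pair.
\begin{itemize}
\item In the first, the selected edges are mapped onto $M$. The red vertices go to the graph $G_i^+$ containing $W$, with the black ones in $W$. The blue vertices go to the graph containing $W'$, with the white ones in $W'$.
\item In the second, the selected edges are mapped onto $M'$, and the roles of $W$ and $W'$ are exchanged.
\end{itemize}

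To construct all these copies, let $Z$ contain each non-exceptional vertex with probability $1/10$. We may assume that each $G_i^+$ is $(\ell+2,\Omega(1),n)$-linked through $Z\cap V_i$, and that $\delta(G_i-Z)\ge1.7m$. First embed the components of all copies greedily into the graphs $G_i-Z$, on the prescribed sides. In each copy we avoid the vertices of its matching, and all vertices at which $\sqrt\kappa\,n$ edges have already been used. There are only $O(\sqrt\kappa\,n)$ of the latter. Then apply Lemma~\ref{lem:extend} to each $G_i^+$, with parameter $O(\theta)$, to embed the rest of the chosen paths through $Z\cap V_i$. Altogether this uses $O(\sqrt\theta\,n)$ edges at any vertex. The only good edges used at exceptional vertices lead to their homes.

Let $U$ be a cluster. The two copies belonging to a pair place every vertex of $T$ in $U$ equally often: never, once or twice. So they reduce the degree sum of $U$ by a multiple of $2m$. They also cover an even number of edges leaving $U$.

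Hence we can orient the $O(1)$ remaining bad edges so that each cluster has as many outgoing as incoming edges. Cover each of them by a further copy of $T$. This copy has a leaf at the head, and is otherwise embedded greedily in the graph $G_i^+$ containing the tail. Together these copies again reduce the degree sum of each cluster by a multiple of $2m$.

The degree sum of $U$ was initially $2m|U|$, and no bad edges remain. So the number of remaining edges inside each cluster is divisible by $m$. By \eqref{eq:transfer} we may assume that every $|\cE_i|$ is divisible by $m$.

\step{5}{Trees with fewer than $\lambda n$ leaves: conclusion}
Suppose that an exceptional vertex $z$ has an odd number of remaining edges to a cell of $G_i$. Then we remove a copy of $T$ which has a leaf at $z$, uses one of these edges, and otherwise lies in $G_i$. This preserves the divisibility of $|\cE_i|$. We need $O(\mu n)$ such copies. We embed them greedily, avoiding the $O(\sqrt\mu\,n)$ vertices at which these copies have already used $\sqrt\mu\,n$ edges. This is possible since $z$ still has at least $\kappa n/2$ neighbours in the cell.

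Finally, apply Lemma~\ref{lem:paths} to each $G_i$, with $E=\cE_i\sm E(G_i)$ and with $\cT$ consisting of $|\cE_i|/m$ copies of $T$. We take $t=2$, and use $1/3$ and $\mu_*$ in place of $\alpha$ and $\mu$. Since $\delta(G_i)\ge1.9m$, we have $mP_{G_i}^2(u,v)\le2/3$. For the same reason $|\cT|\ge0.95q|W|$ for each side $W$, and $|\cT|\ge1.8m$. So (ii) and (iii) hold, and the lemma decomposes $\cE_i$ into copies of $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general} and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The graph $G$ is non-bipartite and $(\ell,\alpha,n)$-linked. Let $m$ be the largest number of edges of a tree in $\cT$, and choose $\lambda\ll\alpha,c,1/\ell,1/t$. If more than $\alpha|\cT|/10$ trees have at least $\lambda n$ leaves, apply Lemma~\ref{lem:leaves}(a) with $E_1=\emptyset$ and with $\alpha/10$ in place of $\alpha$. Otherwise apply Lemma~\ref{lem:paths} with $X=\emptyset$.
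\end{proof}

In the remaining two proofs, to \emph{merge} two trees means to identify a leaf of one with a leaf of the other. This creates no degree above $2$ that was not present before, and a copy of the merged tree contains edge-disjoint copies of both trees.

\begin{proof}[Proof of Theorem~\ref{thm:Dirac}]
We may assume that $\alpha\le1/4$. After adding single edges to $\cT$, we may also assume that $e(\cT)=e(G)$. Merge trees with fewer than $n/10$ edges until at most one such tree is left. Embed that one greedily and delete its edges, which changes each degree by $o(n)$.

Any two vertices still have at least $\alpha n$ common neighbours. All entries of the square of the transition matrix are at most $(1+o(1))/\delta(G)$. The number of remaining trees is at least $(e(G)-n)/((1-\alpha)\delta(G))\ge(1/2+\alpha/3)n$. So Theorem~\ref{thm:general} applies with $\ell=t=2$.
\end{proof}

For almost complete hosts, the largest trees in Theorem~\ref{thm:TPC} are almost spanning. We then use the following special case of the main theorem of~\cite{JKKO}.

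\begin{theorem}[Joos, Kim, K\"uhn and Osthus \cite{JKKO}]\label{thm:JKKO}
For every $\Delta$ there is $\eps>0$ such that the following holds for large $n$. Let $G$ be a graph on $n$ vertices with $\delta(G)\ge(1-\eps)n$. Let $\cT$ be a family of trees of order at most $n$ and maximum degree at most $\Delta$, with $e(\cT)=e(G)$. Suppose that at least $0.6n$ of them have order between $0.1n$ and $0.9n$. Then $G$ decomposes into $\cT$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:TPC}]
Let $r$ be the degree of $G$, and assume that $\Delta\ge2$. By adding paths, we may assume that $k$ is maximal with $\binom k2\le e(G)$. Then $k=\sqrt{rn}\pm1$ and $k\le n$. Add one more path, with fewer than $k$ edges, so that the total number of edges is $e(G)$. Let $\eps\le1/100$ be as in Theorem~\ref{thm:JKKO}. If $r\ge(1-\eps)n$, that theorem applies.

Otherwise $0.7n\le k\le(1-\eps/3)n$. Merge trees with fewer than $n/10$ edges. If one such tree is left over, merge it with a tree which has between $n/10$ and $n/5$ edges. At least $0.59n$ trees remain, and each has at least $n/10$ edges and at most $k$ vertices.

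The graph $G$ is regular and $(2,2\alpha,n)$-linked. So by Proposition~\ref{prop:linked}(iii), there is $t=t(\alpha,\eps)$ such that all entries of $P_G^t$ are at most $(1+\eps/6)/n$. Now apply Theorem~\ref{thm:general}.
\end{proof}

\end{document}
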